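\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\A{\mathbb A}
\newcommand\X{\mathcal X}
\newcommand\Y{\mathcal Y}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cS{\mathcal S}
\newcommand\cV{\mathcal V}
\newcommand\fu{\mathfrak u}
\newcommand\HH{\mathrm H}
\newcommand\Fil{\mathrm F}
\newcommand\dd{\mathrm d}
\newcommand\dR{\mathrm{dR}}
\newcommand\et{\textup{\'et}}
\newcommand\cris{\mathrm{cris}}
\newcommand\loc{\mathrm{loc}}
\newcommand\glob{\mathrm{glob}}
\newcommand\Sel{\mathrm{Sel}}
\newcommand\Lie{\mathrm{Lie}}
\newcommand\DdR{\mathsf D_{\dR}}
\newcommand\eps{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorema}{Theorem}
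\renewcommand\thetheorema{\Alph{theorema}}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\title{A square-root bound in the effective Chabauty--Kim method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the size of Chabauty--Kim loci by a power of the auxiliary prime~$p$ whose exponent is less than~$1$ as soon as Kim's dimension inequality holds with a margin of two. As a consequence, the full Chabauty--Kim locus of a hyperbolic curve has $O(p^{1/2+\eps})$ points, unconditionally in genus~$0$ and subject to the Bloch--Kato Conjecture in general. The implied constant depends only on~$\eps$, the topological type of the curve, the Selmer rank of its Jacobian, and the number of bad or inverted primes.
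\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Chabauty's method, in the non-abelian form due to Kim \cite{Kim05,Kim09}, encloses the rational or $S$-integral points of a hyperbolic curve in a set of $p$-adic points, the Chabauty--Kim locus. Once this locus is known to be finite, one wants to know how large it is. The available estimates depend on three things.
\begin{enumerate}
\item The quotient of the fundamental group which is used.
\item\label{pt:bad} The reduction of the curve at its bad primes.
\item\label{pt:p} The auxiliary prime~$p$.
\end{enumerate}
Kim's Conjecture \cite{BDCKW} predicts that in large depth the locus contains nothing but the $S$-integral points, so that~\eqref{pt:p} ought to play no role. Yet the published general bounds are all at least linear in~$p$, because they count zeroes on one residue disc at a time. In this paper we show that most residue discs do not meet the locus at all. We also replace the dependence on~\eqref{pt:bad} by a dependence on the number of bad primes.
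\smallskip

Let $Y=X\setminus D$ be a smooth hyperbolic curve over~$\Q$, with $X$ projective of genus~$g$ and $D$ reduced of degree~$r$. Fix a finite set~$S$ of primes and a regular model $\X/\Z_S$ of~$X$. Let $\cD$ be the closure of~$D$, put $\Y=\X\setminus\cD$, and fix $b\in\Y(\Z_S)$. For $\ell\notin S$, let $n_\ell$ be the number of irreducible components of $\X_{\F_\ell}$. Let $p\notin S$ be a prime at which $\X$ is smooth and $\cD$ is \'etale. The $\Q_p$-pro-unipotent \'etale fundamental group $U^\et$ of $(Y_{\overline\Q},b)$ has a weight filtration~$W_\bullet$, which is the descending central series if $D=\emptyset$. Let $U$ be a $G_\Q$-equivariant quotient of $U^\et_n:=U^\et/W_{-n-1}$, with graded pieces $V_1,\dots,V_n$, and let
\[
\Y(\Z_S)\subseteq\Y(\Z_p)_{S,U}\subseteq\Y(\Z_p)
\]
be the associated refined Chabauty--Kim locus (see \S\ref{ss:global}).

Extending results of Coleman \cite{Col85} and Balakrishnan--Dogra \cite{BD19} in depths $1$ and~$2$, Betts \cite[Theorems~B and~6.2.1]{Bet} proved the following. Let $c_i^\glob$ and $c_i^\loc$ be the coefficients of
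\[
(1-t^2)^{-\#S}\prod_i(1-t^i)^{-\dim\HH^1_f(G_\Q,V_i)}\quad\text{and}\quad\prod_i(1-t^i)^{-\dim\HH^1_f(G_p,V_i)}\,.
\]
If $\sum_{i\leq m}c_i^\glob<\sum_{i\leq m}c_i^\loc$, then $\#\Y(\Z_S)$ is at most
\begin{equation}\label{eq:betts}
\kappa_p\cdot\prod_{\ell\in S}(n_\ell+r)\cdot\prod_{\ell\notin S}n_\ell\cdot\#\Y(\F_p)\cdot(4g+2r-2)^m\cdot\prod_{i=1}^{m-1}(c_i^\loc+1)\,.
\end{equation}
Here $1<\kappa_p<5$, and for $\ell\in S$ the number $n_\ell$ refers to a regular model over~$\Z_\ell$. The proof bounds the whole of $\Y(\Z_p)_{S,U}$, and Betts, Corwin and Leonhardt \cite{BCL} have worked out what it gives under the Bloch--Kato Conjecture.

To state our main theorem, we put
\[
\theta(c,\nu):=1-\frac{c-1}{2c+2\nu+1}=\frac12+\frac{2\nu+3}{4c+4\nu+2}\,.
\]

\begin{theorema}\label{thm:main}
Define integers
\begin{align*}
c&:=\sum_{i\leq n}\bigl(\dim\HH^1_f(G_p,V_i)-\dim\HH^1_f(G_\Q,V_i)\bigr)-\#S\,,\\
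\nu&:=\sum_{i\leq n/2}\bigl(\dim\HH^1_f(G_\Q,V_i)+\dim\Fil^0\DdR(V_i)\bigr)+\#S\,,
\end{align*}
and suppose that $c\geq1$. Then
\[
\#\Y(\Z_S)\leq\#\Y(\Z_p)_{S,U}\leq C(g,r,n)\cdot\prod_{\ell\notin S}n_\ell\cdot p^{\theta(c,\nu)}\,,
\]
where $C(g,r,n)$ depends only on $g$, $r$ and~$n$.
\end{theorema}

The exponent is less than~$1$ whenever $c\geq2$. More importantly, $\nu$ involves only the first half of the weight filtration. The dimensions of the graded pieces of~$U^\et$ grow exponentially, so in large depth one expects $\nu$ to be about~$\sqrt c$, and the exponent to be close to~$\frac12$.

Theorem~\ref{thm:main} is deduced from a purely local statement. A \emph{weighted affine space} is an affine space over~$\Q_p$ whose coordinates carry positive integer weights, and a morphism is \emph{filtered} if pullback along it does not increase weights (see \S\ref{ss:weighted}).

\begin{theorema}\label{thm:local}
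Let $\Y=\X\setminus\cD$, where $\X/\Z_p$ is a smooth proper curve of genus~$g$ and $\cD$ is an \'etale divisor of degree~$r$, with $2g+r>2$. Let $U^\dR$ be the pro-unipotent de Rham fundamental group of the generic fibre, based at $b\in\Y(\Z_p)$. Let $U$ be a Frobenius-equivariant quotient of $U^\dR/W_{-n-1}$, and let $j\colon\Y(\Z_p)\to\Fil^0\backslash U$ be the de Rham Kummer map.

Let $\lambda\colon\A\to\Fil^0\backslash U$ be a filtered morphism from a weighted affine space. Suppose that $c:=\dim(\Fil^0\backslash U)-\dim\A\geq1$, and that $\Fil^0U\times\A$ has at most~$\nu$ coordinates of weight $\leq n/2$. Then the number of $z\in\Y(\Z_p)$ for which $j(z)$ lies in the Zariski-closure of the image of~$\lambda$ is at most $C(g,r,n)\cdot p^{\theta(c,\nu)}$.
\end{theorema}

\subsubsection*{Remarks}

1) Theorem~\ref{thm:main} applies, after truncating~$U$, whenever \cite[Theorem~B]{Bet} does. Indeed, let $S=\emptyset$ and suppose that $c\leq0$ for each quotient $U/W_{-k-1}$ with $k\leq m$. Then the factors $(1-t^i)^{-1}$ of the local series with $i\leq m$ can be matched injectively with factors $(1-t^{i'})^{-1}$ of the global series having $i'\leq i$, and so $\sum_{i\leq m}c_i^\glob\geq\sum_{i\leq m}c_i^\loc$. For $c=1$ the exponent $\theta=1$ cannot be lowered (Example~\ref{ex:sharp}). We have not made $C(g,r,n)$ explicit, so for small~$p$ one should still use~\eqref{eq:betts}.

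2) The primes in~$S$ contribute no factor to our bound. Since enlarging~$S$ enlarges the locus, any factor~$n_\ell$ can be removed at the cost of lowering~$c$ and raising~$\nu$ by one.

3) The interest of these results lies in the locus. For rational points in genus $g\geq2$, height methods give bounds depending only on~$g$ and the Mordell--Weil rank \cite{DGH,Kuh}, and these are now explicit \cite{YYZ}. Such methods do not apply to $\Y(\Z_p)_{S,U}$, whose points are not known to be algebraic.

4) We do not obtain the bound independent of~$p$ which Kim's Conjecture predicts. Our argument uses zeroes of some order~$A$, saves a factor of about~$A$, and needs $A$ to be at most about~$\sqrt p$. The same exponent~$\frac12$ occurs in the work of Vyugin and Shkredov \cite{VS} on intersections of many translates of a subgroup of~$\F_p^\times$.

\subsection{Application: the full Chabauty--Kim locus}

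Let $\Y(\Z_p)_{S,\infty}$ be the intersection of the loci attached to all the~$U^\et_n$. The Bloch--Kato Conjecture predicts that
\begin{equation}\label{eq:bk}\tag{BK}
\HH^1_f\bigl(G_\Q,(\mathrm{gr}^W_{-i}U^\et)^*(1)\bigr)=0\quad\text{for all $i\geq2$.}
\end{equation}

\begin{theorema}\label{thm:full}
Suppose either that $g=0$ and $p$ is odd, or that \eqref{eq:bk} holds. Let $\rho$ be the $p^\infty$-Selmer rank of the Jacobian of~$X$, and let $s$ be the number of primes~$\ell$ such that $\ell\in S$ or $n_\ell>1$. Then for every $\eps>0$ we have
\[
\#\Y(\Z_p)_{S,\infty}\leq C(g,r,\rho+s,\eps)\cdot p^{1/2+\eps}\,.
\]
The same bound holds in a finite depth depending only on $g$, $r$, $\rho+s$ and~$\eps$.
\end{theorema}

Thus the factor $\#\Y(\F_p)\cdot\prod_\ell n_\ell$ in the bounds of \cite{BCL} is replaced by a constant multiple of $p^{1/2+\eps}$. Under the Tate--Shafarevich Conjecture, $\rho$ is the Mordell--Weil rank for every~$p$. For the $S$-unit equation, where $\Y=\mathbb P^1\setminus\{0,1,\infty\}$ and $2\in S$, we obtain unconditionally that the locus has at most $C(\#S,\eps)\cdot p^{1/2+\eps}$ points.

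Zehavi \cite{Zeh} has recently proved Kim's dimension inequality for projective curves and odd~$p$ without assuming~\eqref{eq:bk}. The depth in that theorem depends on~$p$, so it cannot replace~\eqref{eq:bk} here.

\subsection{Examples}

\begin{example}
Suppose that $Y=X$ and that the Mordell--Weil rank is $g-c<g$. Apply Theorem~\ref{thm:local} with $n=1$ and $\nu=0$, taking for~$\lambda$ the linear extension of the $p$-adic logarithm on the Mordell--Weil group. We find that the classical Chabauty locus has $O_g(p^{(c+2)/(2c+1)})$ points.
\end{example}

\begin{example}
Suppose that $Y=X$, $S=\emptyset$, and that the Jacobian has rational N\'eron--Severi rank~$N$. Quadratic Chabauty uses a central extension~$U$ of $U^\et_1$ by $\Q_p(1)^{N-1}$ \cite[Lemma~3.2]{BD18}. Here $c=g+N-1-\rho$ and $\nu=g+\rho$, so Theorem~\ref{thm:main} saves a power of~$p$ whenever $\rho\leq g+N-3$.
\end{example}

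\begin{example}\label{ex:sharp}
Let $\Y=\mathbb P^1\setminus\{0,1,\infty\}$, $S=\{2\}$, $b=-1$ and $U=U^\et_2=\Q_p(1)^2$, so that $c=1$. The $2$-adic points near the cusp~$1$ give a line in the Selmer scheme, and the corresponding part of the locus is defined by $\log z=0$. It contains the $p-2$ non-trivial roots of unity in~$\Z_p$. So no saving is possible for $c=1$.
\end{example}

\subsection{Outline of the method}

We first show that, after an algebraic change of coordinates, the de Rham Kummer map is integral, and that its reduction modulo~$p$ is the restriction of a rational map $\Theta\colon X_{\F_p}\times\A^1\dashrightarrow U_{\F_p}$. This map has degree $O(p)$ but satisfies a differential equation of bounded degree. The construction is a quantitative form of the inverse Cartier transform of Ogus and Vologodsky \cite{OV}, carried out on a chart of Buium's jet space \cite{Bui}. Related integrality results and congruences appear in \cite{Col87,Bes02b,Cha}.

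This makes available Stepanov's method \cite{Ste}, which Mit'kin \cite{Mit} and Heath-Brown \cite{HB} used to show that the truncated logarithm has $O(p^{2/3})$ roots in~$\F_p$ (see \cite{GW} for truncated polylogarithms). One would like a polynomial in~$\Theta$ vanishing to high order at every point of the locus. However, each parameter of the Selmer scheme multiplies the number of conditions on such a polynomial, and these parameters typically make up a fixed proportion of $\dim U$. This keeps the exponent away from~$\frac12$.

The weight filtration removes the difficulty. A polynomial of weight at most~$n$ is affine-linear in the variables of weight greater than $n/2$. So the image of the Selmer scheme is swept out by cosets of subgroups of~$U$, in a family with only~$\nu$ parameters. We construct a separate auxiliary polynomial for each coset, invariant under the corresponding subgroup. These polynomials span a vector bundle of small rank. Its Wronskian, taken in the manner of St\"ohr and Voloch \cite{SV}, is a single function which vanishes to high order at almost all the points to be counted.

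\subsection*{Overview of sections}

In \S\ref{s:selmer} we cover the image of the Selmer scheme by images of weighted affine spaces. The map~$\Theta$ is constructed in \S\ref{s:modp}, and \S\ref{s:discs} contains the counting argument. These are combined in \S\ref{s:effective} to prove Theorems~\ref{thm:main} and~\ref{thm:local}, and \S\ref{s:full} proves Theorem~\ref{thm:full}. Numbered references to \cite{Bet} follow the arXiv version.

\section{Parametrising Selmer schemes}\label{s:selmer}

\subsection{Weighted affine spaces}\label{ss:weighted}

We use the filtered affine schemes of \cite[\S2]{Bet}. A weighted affine space is such a scheme, with $W_k$ spanned by the monomials of weight at most~$k$. A filtered morphism to a weighted affine space is simply a tuple of functions, each of weight at most that of the corresponding coordinate. Hence any such morphism defined on a closed subscheme with the induced filtration extends to the ambient scheme.

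In exponential coordinates, a unipotent group~$U$ with a weight filtration is a weighted affine space, and its group operations are filtered. If $U^+\leq U$ is a closed subgroup, then $U^+$ and $U^+\backslash U$ are weighted affine spaces too, and $U\to U^+\backslash U$ has a filtered section \cite[Lemma~2.1.9 and its proof]{Bet}.

\subsection{Local Kummer maps}

We keep the notation of Theorem~\ref{thm:main}. For $\ell\neq p$, let $j_\ell\colon Y(\Q_\ell)\to\HH^1(G_\ell,U)$ be the non-abelian Kummer map. The next lemma treats the nodes of the stable reduction as \cite[Lemma~6.1.5]{Bet} treats the cusps. It is a filtered form of the piecewise polynomiality of~$j_\ell$ found by Betts and Dogra \cite{BeD}. The use of annuli in place of long chains of components goes back to Stoll \cite{Sto}.

\begin{lemma}\label{lem:ell}
There is a filtered affine scheme~$\mathcal H_\ell$, containing $\HH^1(G_\ell,U)$ as a closed subscheme with the induced filtration, such that $j_\ell(Y(\Q_\ell))$ is covered by the images of at most $5g+3r$ filtered morphisms $\A^1\to\mathcal H_\ell$. Here the coordinate on~$\A^1$ has weight~$1$.
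\begin{proof}
Choose a finite Galois extension $K/\Q_\ell$ over which the points of~$D$ are rational and $(X,D)$ has split stable reduction. Each~$V_i$ is a direct summand of $\mathrm{gr}^W_{-i}U^\et$ \cite[Lemma~6.0.1]{Bet}, so $\HH^0(G_K,V_i)=0$ by weight--monodromy \cite[Theorem~1.3]{BL}. By \cite[Theorem~2.2.1]{Bet}, the functor $\Lambda\mapsto\HH^1(G_K,U(\Lambda))$ on filtered algebras is represented by a filtered affine scheme~$\mathcal H_\ell$.

No twist of $U(\Lambda)$ by a cocycle has a non-trivial $G_K$-fixed element, since it is an iterated extension of the groups $W_i\Lambda\otimes V_i$. Suppose that the class of a cocycle~$\xi$ on~$G_K$ is fixed by $\mathrm{Gal}(K/\Q_\ell)$. Then for each $\sigma\in G_\ell$ there is a unique $a_\sigma\in U(\Lambda)$ such that
\[
\sigma\bigl(\xi(\sigma^{-1}\tau\sigma)\bigr)=a_\sigma^{-1}\xi(\tau)\tau(a_\sigma)\quad\text{for all $\tau\in G_K$,}
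\]
and by uniqueness $\sigma\mapsto a_\sigma$ is the unique cocycle on~$G_\ell$ extending~$\xi$. So restriction identifies $\HH^1(G_\ell,U)$ with the fixed locus of $\mathrm{Gal}(K/\Q_\ell)$ on~$\mathcal H_\ell$. Being an equaliser, this is a closed subscheme with the induced filtration.

The stable marked reduction has at most $2g-2+r$ components, at most $3g-3+r$ nodes, and $r$ marked points. The Kummer map is constant on the $K$-points reducing to smooth unmarked points of a given component \cite[Proposition~3.8.1]{BeD}, so these are covered by a constant morphism. The points reducing to a given node or marked point lie in an open annulus or punctured disc~$\mathcal A$, whose geometric pro-$p$ fundamental group is $\Z_p(1)$ \cite[Theorem~6.3.5]{Ber}. We may assume that there is a point $b'\in\mathcal A(K)$. A path from $b$ to~$b'$ gives a cocycle~$\xi$ and a $G_K$-equivariant homomorphism $\iota$ from $\Q_p(1)$ to the twist ${}_\xi U$. Composing this path with paths in~$\mathcal A$, we see that the class of any point of $\mathcal A(K)$ is represented by $\iota(\xi')\cdot\xi$ for a $\Q_p(1)$-valued cocycle~$\xi'$. If we place $\Q_p(1)$ in filtration-degree~$-1$, then $\iota$ is filtered. So the same formula defines a map
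\[
W_1\Lambda\otimes\HH^1(G_K,\Q_p(1))\to\HH^1(G_K,U(\Lambda))\,,
\]
natural in~$\Lambda$. As $\HH^1(G_K,\Q_p(1))$ is a line, this is a filtered morphism $\A^1\to\mathcal H_\ell$.
\end{proof}
\end{lemma}

\subsection{The global Selmer scheme}\label{ss:global}

For $\ell\neq p$, let $\mathfrak S_\ell\subseteq\HH^1(G_\ell,U)$ be the Zariski-closure of $j_\ell(Y(\Q_\ell))$ if $\ell\in S$, and of $j_\ell(\Y(\Z_\ell))$ otherwise. The Selmer scheme $\Sel_{S,U}$ parametrises the global classes which are crystalline at~$p$ and lie in~$\mathfrak S_\ell$ at every $\ell\neq p$. Localisation at~$p$ followed by the Bloch--Kato logarithm is a filtered morphism
\[
\loc\colon\Sel_{S,U}\to\Fil^0\backslash\DdR(U)
\]
\cite[Proposition~3.1.10 and \S6]{Bet}. The locus $\Y(\Z_p)_{S,U}$ is the preimage, under the de Rham Kummer map, of the Zariski-closure of the image of~$\loc$.

\begin{proposition}\label{prop:cover}
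Let $\A=\A^{\#S}\times\prod_i\HH^1_f(G_\Q,V_i)$, where the coordinates on $\A^{\#S}$ have weight~$1$ and those on $\HH^1_f(G_\Q,V_i)$ have weight~$i$. Then the image of~$\loc$ is covered by the closures of the images of at most $(5g+3r)^{\#S}\prod_{\ell\notin S}n_\ell$ filtered morphisms $\A\to\Fil^0\backslash\DdR(U)$.
\begin{proof}
By \cite[Lemma~3.2.6]{Bet}, $\Sel_{S,U}$ embeds in $\prod_i\HH^1_f(G_\Q,V_i)\times\prod_{\ell\neq p}\mathfrak S_\ell$ as a closed subscheme with the induced filtration. By Lemma~\ref{lem:ell} and \S\ref{ss:weighted}, $\loc$ therefore extends to a filtered morphism on
\[
\prod_i\HH^1_f(G_\Q,V_i)\times\prod_{\ell\in S}\mathcal H_\ell\times\prod_{\ell\notin S\cup\{p\}}\mathfrak S_\ell\,.
\]
For $\ell\notin S\cup\{p\}$, the scheme $\mathfrak S_\ell$ consists of at most~$n_\ell$ rational points \cite[Lemma~6.1.1]{Bet}. We obtain the desired morphisms by choosing one of these points for each such~$\ell$, and one of the morphisms of Lemma~\ref{lem:ell} for each $\ell\in S$.
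\end{proof}
\end{proposition}

\section{Coleman functions modulo \texorpdfstring{$p$}{p}}\label{s:modp}

In this section and the next we use the notation of Theorem~\ref{thm:local}. All implied constants depend only on $g$, $r$ and~$n$, and \emph{we assume that $p$ is sufficiently large in terms of $g$, $r$ and~$n$}. Generic fibres are denoted by italic letters, and reductions modulo~$p$ by bars.

\subsection{An affine open}\label{ss:affine}

By Riemann--Roch there are functions $x,x'$ on $\X\setminus b$ whose poles along~$b$ have orders exactly $2g+1$ and $2g+2$ on both fibres. Let $Q(x,T)\in\Z_p[x,T]$ be the characteristic polynomial of~$x'$ over $\Z_p[x]$, and put $\Delta=\frac{\partial Q}{\partial T}(x,x')$. The two pole orders are coprime, so $x$ and~$x'$ generate the function field of each fibre. Since $p>2g+1$, it follows that $\bar\Delta\neq0$.

Let $\bar E$ be the reduced divisor consisting of~$\bar b$, the fibres of~$\bar x$ which meet~$\bar\cD$ or contain a zero of~$\bar\Delta$, and one further fibre over a point of $\A^1(\F_p)$. Then $2g+2\leq\deg\bar E=O(1)$. We lift $\bar E$ to an \'etale divisor $\cE\supseteq\cD\cup b$, and put $\Y^\circ=\X\setminus\cE=\operatorname{Spec}R$. For $k\geq1$, let
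\[
R_k:=\HH^0(\X,\cO(k\cE))\quad\text{and}\quad\Omega_k:=\HH^0(\X,\Omega^1((k+1)\cE))\,.
\]
These line bundles have no~$\HH^1$ on either fibre. So $R_k$ and $\Omega_k$ commute with reduction modulo~$p$, and $k\leq\operatorname{rk}R_k=O(k)$. The function $\bar x$ is \'etale outside~$\bar E$, so $\partial:=\dd/\dd x$ is a derivation of~$\bar R$. We lift it to a vector field~$v$ on~$\Y^\circ$ with poles of order $O(1)$ along~$\cE$.

We can integrate the polar part of a form term by term, and since $\HH^1(\X,\cO(\cE))=0$, every integral polar part is that of an element of~$R$, up to a simple pole. This gives
\begin{equation}\label{eq:reduce}
p^{\lfloor\log k/\log p\rfloor}\Omega_k\subseteq\Omega_1+\dd R_k\,.
\end{equation}
We fix forms $\omega_i\in\Omega_1$ lifting a basis of $\bar\Omega_1/\dd\bar R_1$. By Nakayama's Lemma and~\eqref{eq:reduce}, they span $\HH^1_\dR(Y^\circ)$.

\subsection{Moderate functions}

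Let $\hat R$ be the $p$-adic completion of~$R$, and let $\phi\colon\hat R\to\hat R$ be the unique lift of Frobenius with $\phi(x)=x^p$. On $1$-forms we write $\zeta:=p^{-1}\phi^*$, so that $\zeta(a\,\dd x)=\phi(a)x^{p-1}\dd x$. We need a uniform version of overconvergence.

\begin{definition}
An element of $\hat R$ is \emph{moderate} if it has the form $\sum_{i\geq0}p^if_i$ with $f_i\in R_{Cp(i+1)}$ and $C=O(1)$. Moderate forms are defined in the same way, using $\Omega_{Cp(i+1)}$.
\end{definition}

Moderate functions are overconvergent, and their reductions lie in $\bar R_{O(p)}$. Sums, products and differentials of moderate elements are moderate, as is the quotient by~$p$ of a moderate element divisible by~$p$. Each such operation may increase~$C$, but we will only perform $O(1)$ of them.

\begin{lemma}\label{lem:phi}
If $f\in R_{O(1)}$ and $\eta\in\Omega_{O(1)}$, then $\phi(f)$ and $\zeta(\eta)$ are moderate.
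\begin{proof}
A monomial of degree~$l$ in moderate functions with constant~$C$ has the form $\sum_jp^jf_j$ with $f_j\in R_{Cp(j+l)}$. Hence substituting moderate functions into a series $\sum_ip^iH_i$, where $H_i$ is a polynomial over~$\Z_p$ of degree $O(i+1)$, gives a moderate function. This has two consequences.

Firstly, if $f$ is moderate and $\bar f\in\bar R^\times$, then $f^{-1}$ is moderate. Indeed, $\bar f^{-1}$ lifts to some $f'\in R_{O(p)}$, and if $ff'=1-pf''$ then $f^{-1}=f'\sum_ip^if''^i$.

Secondly, $\phi(x')$ is moderate. Indeed, write $\phi(x')=x'^p+pw$. Expanding $Q(x^p,\phi(x'))=0$ and dividing by $p\frac{\partial Q}{\partial T}(x^p,x'^p)$ gives an equation
\[
w=c_0+\sum_{j\geq2}p^{j-1}c_jw^j
\]
with moderate coefficients. Solving it by iteration gives $w=\sum_ip^iH_i(c_0,c_2,\dots)$ with $\deg H_i\leq2i+1$.

Now let $f\in R_k$ with $k=O(1)$, and let $\chi$ be the characteristic polynomial of~$x$ on $\cO(\cE\setminus b)$. Then $\chi(x)^kf$ is integral over $\Z_p[x]$, so $\Delta\chi(x)^kf\in\Z_p[x,x']$ by Euler's formula for the dual of a power basis. This polynomial can be taken of degree $O(1)$, since the monomials $x^ix'^j$ with $j\leq2g$ have distinct pole orders. By the choice of~$\bar E$, the reduction of $\Delta\chi(x)^k$ is a unit in~$\bar R$. It follows that $\phi(f)$ is moderate. Finally, $\eta/\dd x=\eta(v)/v(x)$ is a quotient of elements of $R_{O(1)}$ whose denominator reduces to~$1$, so $\zeta(\eta)$ is moderate too.
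\end{proof}
\end{lemma}

Decompositions of the following kind were used by Coleman \cite{Col87}. What we need in addition is the control on poles.

\begin{lemma}\label{lem:split}
Every moderate form~$\alpha$ can be written as $\zeta(\eta)+\dd f$, with $\eta\in\Omega_{O(1)}$ and $f$ moderate.
\begin{proof}
\emph{Step 1: the statement holds up to $p$ times a moderate form.} The Cartier operator takes $\bar\alpha\in\bar\Omega_{O(p)}$ into $\bar\Omega_{O(1)}$. Lift the result to $\eta\in\Omega_{O(1)}$. The reduction of $\alpha-\zeta(\eta)$ is killed by the Cartier operator, and lies in $\bar\Omega_{pk}$ for some $k=O(1)$. So it is locally the differential of a section of $\cO(pk\bar E)$. The local primitives differ by $p$th powers of sections of $\cO(k\bar E)$, a line bundle with no~$\HH^1$. Hence there is a global primitive in $\bar R_{pk}$, which we lift to~$R_{pk}$.

\emph{Step 2: $p\alpha$ is the sum of an element of~$\Omega_1$ and the differential of a moderate function.} Write $\alpha=\sum p^i\alpha_i$ with $\alpha_i\in\Omega_{Cp(i+1)}$. Since $p>2C$, we have $Cp(i+1)<p^{\lfloor i/2\rfloor+2}$. So \eqref{eq:reduce} gives
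\[
p^{i+1}\alpha_i\in p^{\lceil i/2\rceil}\bigl(\Omega_1+\dd R_{Cp(i+1)}\bigr)\,,
\]
and we sum over~$i$.

\emph{Step 3: conclusion.} Using Step~1 twice and then Step~2, we see that the statement holds up to an element of $p\Omega_1$. Apply this to a basis of~$\Omega_1$, written as a column vector~$\boldsymbol\alpha$. We obtain $(1-pM)\boldsymbol\alpha=\zeta(\boldsymbol\eta)+\dd\boldsymbol f$ for a matrix~$M$ over~$\Z_p$. Inverting $1-pM$ proves the statement for elements of~$\Omega_1$, and hence in general.
\end{proof}
\end{lemma}

\subsection{The de Rham Kummer map}\label{ss:kummer}

The de Rham paths from~$b$ to a varying point~$y$ form a right $U$-torsor with connection on~$Y$. Recall from \cite[\S4.2]{Bet} that $j(y)$ is the class of $(\gamma_y^\dR)^{-1}\gamma_y^\cris$, where $\gamma_y^\dR$ is a path in~$\Fil^0$ and $\gamma_y^\cris$ is the Frobenius-invariant path. Choose an algebraic section~$\gamma$ of this torsor over the affine curve~$Y^\circ$. Then $J(y):=\gamma_y^{-1}\gamma_y^\cris$ is a $U$-valued Coleman function on~$\Y^\circ$, satisfying
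\[
\dd J=\omega J
\]
for a $\Lie(U)$-valued algebraic form~$\omega$. Multiplying $\gamma$ by $\exp(f)$, with $f$ valued in $W_{-k}\Lie(U)$, changes $\omega$ by $-\dd f$ modulo $W_{-k-1}$. By induction on~$k$ we may therefore arrange that
\[
\omega=\sum_i\omega_ie_i\quad\text{with $e_i\in\Lie(U)$.}
\]
The de Rham fundamental group of~$Y^\circ$ surjects onto~$U$, so the~$e_i$ generate $\Lie(U)$.

Let $\fu$ be the $\Z_p$-Lie algebra generated by the~$e_i$. It is a lattice in $\Lie(U)$, and as $p>n$ it defines a model of~$U$ over~$\Z_p$, which we also call~$U$. A basis of~$\fu$ adapted to the filtration $\fu\cap W_\bullet$ gives exponential coordinates $u=(u_1,\dots,u_d)$, with weights between $1$ and~$n$, where $d=O(1)$. We write $\Z_p[u]_{\leq k}$ for the polynomials of weight at most~$k$. Right translation on $\Z_p[u]_{\leq n}$ realises~$U$ as a group of unitriangular matrices of size $O(1)$. The~$u_i$ are among the matrix entries, and any product of $n+1$ elements of~$\fu$ vanishes.

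\begin{definition}
Let $\A$ be a weighted affine space, possibly a point. A morphism $Y^\circ\times\A\to U$ over~$\Q_p$ is \emph{admissible} if each~$u_i$ pulls back to a polynomial on~$\A$, of weight at most that of~$u_i$, with coefficients in $R_{O(1)}[1/p]$.
\end{definition}

No condition is imposed on the $p$-adic size of the coefficients. Admissibility is preserved by products, inverses and composition over~$Y^\circ$. We will verify it using the following observation.
\begin{itemize}
\item[($*$)] In characteristic~$0$, consider two connections given near a point by strictly triangular matrices of size $O(1)$, with poles of order $O(1)$. Then any meromorphic horizontal map between them has a pole of order $O(1)$.
\end{itemize}
Indeed, the connection on the space of maps is again strictly triangular, so the entries of a horizontal map are found by $O(1)$ successive integrations.

\begin{lemma}\label{lem:beta}
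There is an admissible $\beta\colon Y^\circ\to U$ such that $j(z)$ is the class of $\beta(z)J(z)$ for all $z\in\Y^\circ(\Z_p)$.
\begin{proof}
Let $\alpha$ be one of the coordinates on $\Fil^0\backslash U$. The proofs of \cite[Theorem~4.2.5 and Proposition~4.2.8]{Bet} provide a unipotent log-connection~$\mathcal F$ on $(X,D)$, coming from a representation of~$U$ of dimension $O(1)$, a vector $\sigma\in\mathcal F_b$, and a map $\tau\colon\mathcal F\to\cO_X$, such that
\[
\alpha\bigl((\gamma^\dR_y)^{-1}\gamma_y\bigr)=\tau_y(\gamma_y\sigma)\,.
\]
Now $\gamma$ is a horizontal isomorphism from $(\cO\otimes\mathcal F_b,\dd-\omega)$ to~$\mathcal F$ over~$Y^\circ$. By~($*$), the right-hand side therefore lies in $R_{O(1)}[1/p]$. These functions define a morphism $Y^\circ\to\Fil^0\backslash U$, and we let $\beta$ be its composite with a filtered section $\Fil^0\backslash U\to U$.
\end{proof}
\end{lemma}

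\subsection{Reduction modulo \texorpdfstring{$p$}{p}}

Let $t$ be a new variable, and define a derivation of $\bar R[t]$ by
\[
\delta:=\partial+x^{p-1}\partial_t\,.
\]

\begin{proposition}\label{prop:theta}
There are an admissible morphism $\Phi\colon Y^\circ\times U\to U$ and a point $\Theta\in U(\bar R[t])$ with the following properties.
\begin{enumerate}
\item\label{theta:degree} Each $u_i(\Theta)$ lies in $\bar R_{O(p)}[t]$, and its degree in~$t$ is at most the weight of~$u_i$.
\item\label{theta:ode} We have $\delta\Theta=(\bar\omega/\dd x)\Theta$.
\item\label{theta:values} For every $z\in\Y^\circ(\Z_p)$, the point $\Phi(z,J(z))$ lies in $U(\Z_p)$, and reduces to $\Theta(\bar z,t_z)$ for some $t_z\in\F_p$.
\end{enumerate}
\begin{proof}
\emph{Step 1: there are $\eta\in\fu\otimes\Omega_{O(1)}$ and $\Psi\in U(\hat R)$, with moderate coordinates, such that}
\begin{equation}\label{eq:psi}
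\dd\Psi=\omega\Psi-\Psi\zeta(\eta)\,.
\end{equation}
Start from $\Psi=1$ and $\eta=0$, and suppose inductively that the moderate form $\Psi^{-1}\omega\Psi-\Psi^{-1}\dd\Psi-\zeta(\eta)$ takes values in $W_{-k}\fu$. By Lemma~\ref{lem:split} it equals $\zeta(\eta')+\dd f$, with $\eta'$ and~$f$ valued in $W_{-k}\fu$. After replacing $\Psi$ by $\Psi\exp(f)$ and $\eta$ by $\eta+\eta'$, it takes values in $W_{-k-1}\fu$. After $n$ steps it is zero.

\emph{Step 2: construction of~$\Phi$.} Unipotent connections on~$Y^\circ$ are equivalent to unipotent overconvergent isocrystals on the special fibre of~$\Y^\circ$ \cite[Lemma~4.1.4]{Bet}. So $U$-torsors with connection of either kind are classified by conjugacy classes of homomorphisms to~$U$ from the de Rham fundamental group of~$Y^\circ$. Pullback by~$\phi$ corresponds to composition with a Frobenius automorphism~$\phi_*$ of that group.

Let $\varrho$ and $\varrho'$ classify $\dd-\omega$ and $\dd-\eta/p$. Equation~\eqref{eq:psi} says that $\varrho'\circ\phi_*$ is conjugate to~$\varrho$. Since the quotient~$U$ and its weight filtration are Frobenius-equivariant, we have $\varrho\circ\phi_*^{-1}=\varphi\circ\varrho$ for a filtered automorphism~$\varphi$ of $U_{\Q_p}$. Hence there is an algebraic gauge transformation $\beta'\colon Y^\circ\to U$ from $\dd-\varphi(\omega)$ to $\dd-\eta/p$. It is admissible by~($*$).

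For any $u_0\in U(\Q_p)$, the Coleman function $J':=\beta'\varphi(J)u_0$ satisfies $\dd J'=p^{-1}\eta J'$. By~\eqref{eq:psi}, $\Psi\cdot\phi^*J'$ then satisfies the same differential equation as~$J$. Coleman functions are preserved by~$\phi^*$, and those killed by~$\dd$ are constant \cite[\S4]{Bes02a}. So we can choose~$u_0$ such that
\begin{equation}\label{eq:JJ}
J=\Psi\cdot\phi^*J'\,.
\end{equation}
We put $\Phi(y,u):=u\cdot(\beta'(y)\varphi(u)u_0)^{-1}$. This is admissible, and $\Phi(z,J(z))=J(z)J'(z)^{-1}$.

\emph{Step 3: construction of~$\Theta$.} Write $\eta=a\,\dd x$ with $a\in\fu\otimes\hat R$, and let $a^F$ be obtained from~$\bar a$ by raising its coordinates to the $p$th power. Put
\[
\Theta:=\bar\Psi\cdot\exp(ta^F)\,.
\]
Property~\eqref{theta:degree} holds because the group law is filtered. Reducing~\eqref{eq:psi} gives $\partial\Theta=(\bar\omega/\dd x)\Theta-x^{p-1}\Theta a^F$, while $\partial_t\Theta=\Theta a^F$. This proves~\eqref{theta:ode}.

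For~\eqref{theta:values}, parametrise the $\Z_p$-points in the residue disc of~$z$ by $x=x(z)+pt$. The point $\phi(z)$ lies in this disc, with parameter $t_1=(x(z)^p-x(z))/p$. By~\eqref{eq:JJ} we have $\Phi(z,J(z))=\Psi(z)T(t_1)$, where $T=J'\cdot J'(z)^{-1}$ solves
\[
\frac{\dd T}{\dd t}=\Bigl(\sum_{k\geq0}p^ka_kt^k\Bigr)T\,,\qquad T(0)=1\,.
\]
Here $a_k\in\fu$ are the Taylor coefficients of~$a$ at~$z$. Solving by iterated integration expresses~$T$ as a sum of terms $p^ka_{k_1}\cdots a_{k_l}t^{k+l}/N$, where $l\leq n$, $k=\sum k_i$, and $N$ is a product of~$l$ positive integers $\leq k+l$. The terms with $k=0$ sum to $\exp(ta(z))$. The others have valuation at least $k-n\lfloor\log(k+n)/\log p\rfloor$, which is positive as $p$ is large, and tends to infinity with~$k$. So $T(t_1)\equiv\exp(t_1a(z))$ modulo~$p$. Finally, $\bar a(\bar z)=a^F(\bar z)$ because $\bar z$ is $\F_p$-rational, and we take $t_z=\bar t_1$.
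\end{proof}
\end{proposition}

\section{Bounding the number of residue discs}\label{s:discs}

From now on we extend scalars on the special fibre to $\Bbbk:=\overline\F_p$ without changing notation. We write $K$ for the function field of the special fibre $\bar X$ over~$\Bbbk$.

For $e\in\fu$, let $L_e$ be the derivation of $\Z_p[u]$ obtained by differentiating left translation by $\exp(e)$. It strictly lowers weights and commutes with right translations. We define a derivation of $R[u]$ by
\[
\nabla:=v+\sum_i\omega_i(v)L_{e_i}\,.
\]
It raises pole orders by $O(1)$ and does not raise weights. By Proposition~\ref{prop:theta}\eqref{theta:ode},
\begin{equation}\label{eq:chain}
\delta\bigl(P(\Theta)\bigr)=(\nabla P)(\Theta)\quad\text{for all $P\in\bar R[u]$.}
\end{equation}

\subsection{A zero estimate}

The following is a version in characteristic~$p$ of Shidlovskii's lemma \cite{Shi}. It is essential for us that the main hypothesis involves only the dimension of~$V$, which may be far smaller than that of the space of all polynomials of the same weight.

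\begin{lemma}\label{lem:zero}
There is an $\eps_0>0$, depending only on $g$, $r$ and~$n$, with the following property. Let $V\subseteq\Bbbk[u]_{\leq p-1}$ be a subspace stable under all~$L_e$, and let $A\geq1$ satisfy $(A+\dim V)\dim V\leq\eps_0p$. Then for every non-zero $P\in\bar R_A\otimes V$, the functions $\nabla^iP$ for $i\geq0$ have no common zero on $\Y^\circ(\Bbbk)\times U(\Bbbk)$.
\begin{proof}
Let $N\leq\dim V$ be maximal such that $P,\nabla P,\dots,\nabla^{N-1}P$ are linearly independent over~$K$. Their span $\mathcal W\subseteq K\otimes V$ is stable under~$\nabla$. So their exterior product $\Pi\in\bar R_M\otimes\bigwedge^NV$ satisfies $\nabla\Pi=f\Pi$ for some $f\in K$. Here $M=O(N(A+N))$, and we choose~$\eps_0$ so that $M\deg\bar E<p$.

Take a basis of $\bigwedge^NV$ in which all the $L_{e_i}$ are strictly lower triangular. The first non-zero coordinate~$\pi$ of~$\Pi$ then satisfies $\partial\pi=f\pi$. So $w:=\Pi/\pi$ is horizontal, and its coordinates~$w_k$ are rational functions of degree less than~$p$.

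We claim that $w$ is constant and killed by every~$L_{e_i}$. Suppose that $w_1,\dots,w_{k-1}$ are constant. Then
\[
\dd w_k=-\sum_i(L_{e_i}w)_k\,\bar\omega_i\,,
\]
and the coefficients $(L_{e_i}w)_k$ are constant. All poles of~$w_k$ have order less than~$p$, so differentiation raises their order by exactly one, and hence $w_k\in\bar R_1$. The~$\bar\omega_i$ are independent modulo $\dd\bar R_1$, so all the $(L_{e_i}w)_k$ vanish and $\dd w_k=0$. As $w_k$ has degree less than~$p$, it is constant. The claim follows by induction.

Thus $\mathcal W=K\otimes V_0$ for a non-zero subspace $V_0\subseteq V$ stable under the~$L_{e_i}$. A non-zero element of~$V_0$ of least weight is killed by the~$L_{e_i}$, hence by all~$L_e$, as the~$e_i$ generate~$\fu$. So all its partial derivatives vanish, and having degree less than~$p$, it is constant. Therefore $1\in V_0$.

In a basis of~$V_0$, the matrix of $P,\dots,\nabla^{N-1}P$ has entries in~$\bar R$ and determinant in $\Bbbk^\times\pi$. By Cramer's rule, $\pi$ lies in the ideal of $\bar R[u]$ generated by all the $\nabla^iP$. This ideal is stable under~$\nabla$, so contains every $\partial^i\pi$. These have no common zero, since all zeroes of~$\pi$ have order less than~$p$.
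\end{proof}
\end{lemma}

\subsection{Wronskians}

For positive integers $A$ and~$m$ we put
\[
\cP:=R_A\otimes\Z_p[u]_{\leq nm}\,.
\]
The next lemma counts points at which \emph{some} member of a small family of polynomials vanishes to high order.

\begin{lemma}\label{lem:wronskian}
Let $B\geq1$ satisfy $2(nm+1)B\leq A<p$, and let $\cS\subseteq\cO_{\bar X}\otimes\bar\cP$ be a subbundle of rank at most~$B$ and degree at least $-Bm$. Let $\Sigma$ be the set of $z\in\Y^\circ(\F_p)$ for which there are $t_0\in\Bbbk$ and an element~$P$ of the fibre of~$\cS$ at~$z$ such that
\[
(\nabla^iP)\bigl(z,\Theta(z,t_0)\bigr)
\]
vanishes for all $i<A$, but not for all~$i$. Then $\#\Sigma=O(pm^2B/A)$.
\begin{proof}
\emph{Step 1: a bundle of functions.} Let $F\colon\bar X\to\bar X$ be the $\Bbbk$-linear Frobenius. It has degree~$p$, it fixes the $\F_p$-points, and $F^*K=K^p$. Define
\[
\mu\colon K\otimes\bar\cP\to K[t]\,,\qquad f\otimes P\mapsto F^*(f)\cdot P(\Theta)\,.
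\]
By Proposition~\ref{prop:theta}\eqref{theta:degree}, each $P(\Theta)$ has degree at most~$nm$ in~$t$ and coefficients in~$\bar R_M$, with $M=O(pm)$. So the maps $\partial_t^k\circ\mu$ for $0\leq k\leq nm$ define an $\cO_{\bar X}$-linear map
\[
\cS^{\oplus(nm+1)}\to\bigoplus_{k=0}^{nm}F_*\cO(M\bar E)\cdot t^k\,.
\]
Its image~$\cV$ is a vector bundle, of some rank $N\leq(nm+1)B\leq A/2$. Its kernel is a subsheaf of a trivial bundle, so has degree $\leq0$. Hence $\deg\cV\geq-(nm+1)Bm$.

\emph{Step 2: its Wronskian.} The generic fibre of~$\cV$ is a $K^p$-subspace of $K[t]$ which is stable under~$\partial_t$. For a basis $f_1,\dots,f_N$ of it, put
\[
\mathrm{Wr}:=\det(\delta^{i-1}f_k)_{1\leq i,k\leq N}\,.
\]
The derivation $\delta^p$ kills~$K$ and takes $t$ to $(p-1)!=-1$, so $\delta^p=-\partial_t$. The field of constants of~$\delta$ in $K(t)$ is therefore $K^p(t^p)$. The~$f_k$ have degree less than~$p$ in~$t$, so remain independent over this field. By the Wronskian criterion, which holds in any differential field, $\mathrm{Wr}\neq0$.

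By Taylor's formula, the translations $t\mapsto t+t'$ for $t'\in\Bbbk$ preserve the $K^p$-span of the~$f_k$ and act on it unipotently. They commute with~$\delta$, so they fix~$\mathrm{Wr}$. Thus $\mathrm{Wr}\in K^\times$.

The operator $\partial$ raises pole orders along~$\bar E$ by $O(1)$. The operator $x^{p-1}\partial_t$ raises them by $O(p)$, but can act at most~$nm$ times before giving zero. So for $i<N$, the operator $\delta^i$ takes local sections of~$\cV$ to polynomials whose coefficients have poles of order $O(pm)$. The Wronskian is therefore a non-zero map of line bundles
\[
F^*\det\cV\to\cO(M'\bar E)\,,\qquad M'=O(Npm)\,.
\]
Counted with multiplicity, it has $M'\deg\bar E-p\deg\cV=O(pm^2B)$ zeroes.

\emph{Step 3: vanishing on~$\Sigma$.} Let $z$, $t_0$ and~$P$ be as in the statement. Extend $P$ to a local section of~$\cS$, and let $f$ be its image under~$\mu$. Since $\delta$ kills $F^*K$ and $F(z)=z$, equation~\eqref{eq:chain} gives
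\[
(\delta^if)(z,t_0)=(\nabla^iP)\bigl(z,\Theta(z,t_0)\bigr)\,.
\]
These values are not all zero. So $f$ is not of the form $F^*(\varpi)f'$, with $\varpi$ a uniformiser at~$z$ and $f'$ a local section of~$\cV$. Hence $f$ belongs to a basis of the stalk of~$\cV$ at~$z$. The Wronskian of this basis is a combination of $f,\dots,\delta^{N-1}f$ with coefficients in $\cO_{\bar X,z}[t]$. So $\partial^i\mathrm{Wr}=\delta^i\mathrm{Wr}$ vanishes at~$z$ for $i\leq A-N$. As $A<p$, the Wronskian has a zero of order greater than $A-N\geq A/2$ at~$z$, and the lemma follows from Step~2.
\end{proof}
\end{lemma}

\subsection{Constructing the auxiliary polynomials}

\begin{proposition}\label{prop:discs}
Let $c\geq1$, and let $\A$ be a weighted affine space of dimension $d-c$ having at most~$\nu$ coordinates of weight $\leq n/2$. Let $\Gamma\colon Y^\circ\times\A\to U$ be admissible, and let $Z$ be the set of $z\in\Y^\circ(\Z_p)$ for which $\Phi(z,J(z))$ lies in the Zariski-closure of $\Gamma(\{z\}\times\A)$. Then $Z$ meets $O(p^{\theta(c,\nu)})$ residue discs.
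\begin{proof}
Write $\xi$ for the coordinates of weight $\leq n/2$, and $\xi'$ for the others. Since $\theta(c,\nu)$ is non-decreasing in~$\nu$, we may assume that there are exactly~$\nu$ of the former.

\smallskip
\emph{Step 1: a family of cosets.} Let $\mathfrak n:=W_{-\lfloor n/2\rfloor-1}\Lie(U)$, which is an abelian ideal, and put $\Gamma_0(y,\xi):=\Gamma(y,\xi,0)$. The morphism $\Gamma_0^{-1}\Gamma$ is admissible and equals~$1$ at $\xi'=0$. So each monomial in its coordinates involves one of the variables~$\xi'$. For weight reasons it involves just one, to the first power, and occurs only in coordinates of weight $>n/2$. Thus
\begin{equation}\label{eq:coset}
\Gamma(y,\xi,\xi')=\Gamma_0(y,\xi)\cdot\exp\Bigl(\sum_k\xi'_k\Lambda_k(y,\xi)\Bigr)
\end{equation}
for some $\mathfrak n$-valued functions~$\Lambda_k$. Let $\mathfrak h$ be their span over the function field of $Y^\circ\times\A^\nu$, and put
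\[
h:=d-\dim\mathfrak h\geq c+\nu\,.
\]

Each element of~$U$ is uniquely $\exp(u')\exp(u'')$, with $u'$ in the span of the basis vectors of weight $\leq n/2$ and $u''\in\mathfrak n$. This change of coordinates is filtered in both directions, and right multiplication by $\exp(\mathfrak n)$ translates~$u''$. Let $q_1,\dots,q_h$ consist of the coordinates of~$u'$ and a basis of the linear forms in~$u''$ which vanish on~$\mathfrak h$. These are algebraically independent polynomials in~$u$ of weight at most~$n$, invariant under right multiplication by $\exp(\mathfrak h)$. By Cramer's rule, we may take their coefficients to be polynomials in~$\xi$ of degree $O(1)$ with coefficients in $R_{O(1)}[1/p]$.

For $(y,\xi)$ in a dense Zariski-open set, the span $\mathfrak h_{y,\xi}$ of the $\Lambda_k(y,\xi)$ has dimension $d-h$. For such a point, let $V_{y,\xi}$ be the space of polynomials of weight $\leq nm$ which are invariant under right multiplication by $\exp(\mathfrak h_{y,\xi})$. It is stable under all~$L_e$. Its elements are polynomials of degree $\leq nm$ in $h$ linear forms in $(u',u'')$, so
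\begin{equation}\label{eq:dimV}
\dim V_{y,\xi}=O(m^h)\,.
\end{equation}

\smallskip
\emph{Step 2: a family of polynomials.} Put
\[
m:=\lfloor\eps_1p^{1/(2h+1)}\rfloor\quad\text{and}\quad A:=\lfloor\eps_1m^{h+1}\rfloor\,,
\]
where $\eps_1>0$ is sufficiently small in terms of $g$, $r$ and~$n$. As $p$ is large, so is~$m$, and $m\leq A<p$. We consider families
\[
P=\sum_{|I|\leq m}P_I\,q^I\in\cO(Y^\circ\times\A^\nu)\otimes\cP\,,\qquad P_I\in R_m\otimes\Q_p[\xi]_{\deg\leq m}\otimes R_A\,.
\]
The first two tensor factors of~$P_I$ are functions of the parameters $(y,\xi)$, and the last belongs to~$\cP$. We write $P_{y,\xi}$ for the member of the family at $(y,\xi)$. The space of such families has dimension $\gg m^{h+\nu+1}A$.

We impose the conditions
\begin{equation}\label{eq:conditions}
(\nabla^iP_{y,\xi})\bigl(y,\Gamma_0(y,\xi)\bigr)=0\quad\text{for $0\leq i<A$,}
\end{equation}
identically in $(y,\xi)$. For each~$i$, the left-hand side is a polynomial in~$\xi$ of degree $O(m)$ with coefficients in $R_{O(A)}[1/p]$. So \eqref{eq:conditions} amounts to $O(A^2m^\nu)$ linear equations, and for small~$\eps_1$ it has a solution $P\neq0$. Since $\nabla$ commutes with right translations, \eqref{eq:coset} shows that
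\begin{equation}\label{eq:vanishing}
(\nabla^iP_{y,\xi})\bigl(y,\Gamma(y,\xi,\xi')\bigr)=0\quad\text{for $0\leq i<A$ and all $(y,\xi,\xi')$.}
\end{equation}

\smallskip
\emph{Step 3: the bundle they span.} Expand $P$ in monomials in~$\xi$. There are $O(m^\nu)$ coefficients, each lying in $R_{O(m)}\otimes\cP[1/p]$. Choose among them a maximal family independent over the function field of~$Y^\circ$, say of size~$N_0$, and let $\Pi$ be its exterior product. After scaling by a power of~$p$, we have
\[
\Pi\in R_{O(m^{\nu+1})}\otimes\textstyle\bigwedge^{N_0}\cP\,,\qquad\bar\Pi\neq0\,,\qquad P_{y,\xi}\wedge\Pi(y)=0\,.
\]
The reduction $\bar\Pi$ satisfies the Pl\"ucker relations, so defines a subbundle $\cS\subseteq\cO_{\bar X}\otimes\bar\cP$ of rank~$N_0$. It is a rational section of $\det\cS$ with $O(m^{\nu+1})$ poles. Hence $\cS$ has rank at most~$B$ and degree at least $-Bm$, for some $B=O(m^\nu)$. Since $h>\nu$ and $m$ is large, we have $2(nm+1)B\leq A$. Note also that $\bar\Pi$ vanishes at only $O(m^{\nu+1})$ points.

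\smallskip
\emph{Step 4: specialisation.} Let $z\in Z$ with $\bar\Pi(\bar z)\neq0$. We claim that $\bar z$ lies in the set~$\Sigma$ of Lemma~\ref{lem:wronskian}.

A constructible set is $p$-adically dense in the $\C_p$-points of its Zariski-closure. So $\Phi(z,J(z))$ is a limit of points $\Gamma(z,\xi,\xi')$. Consider the set of $(y,\xi,\xi')\in\Y^\circ(\cO_{\C_p})\times\A(\C_p)$ such that $y$ reduces to~$\bar z$, and $\Gamma(y,\xi,\xi')$ is integral and reduces to $\Theta(\bar z,t_z)$. By Proposition~\ref{prop:theta}\eqref{theta:values} this set is non-empty. It is $p$-adically open, hence Zariski-dense. So it contains a point at which $P_{y,\xi}\neq0$ and $\dim\mathfrak h_{y,\xi}=d-h$.

Scale $P_{y,\xi}$ to lie in $\cP\otimes\cO_{\C_p}$ with non-zero reduction $\bar P\in\bar\cP$. Then $\bar P\wedge\bar\Pi(\bar z)=0$, so $\bar P$ lies in the fibre of~$\cS$ at~$\bar z$. Reducing~\eqref{eq:vanishing} shows that $\nabla^i\bar P$ vanishes at $(\bar z,\Theta(\bar z,t_z))$ for $i<A$. On the other hand, $\bar P\in\bar R_A\otimes V$, where $V$ is the reduction of $V_{y,\xi}\cap\cO_{\C_p}[u]$. This space consists of polynomials of weight $\leq nm<p$, is stable under all~$L_e$, and has the same dimension as $V_{y,\xi}$. By~\eqref{eq:dimV},
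\[
(A+\dim V)\dim V=O(m^{2h+1})\,,
\]
which is at most $\eps_0p$ for small~$\eps_1$. So by Lemma~\ref{lem:zero}, some $\nabla^i\bar P$ does not vanish at $(\bar z,\Theta(\bar z,t_z))$. This proves the claim.

\smallskip
\emph{Step 5: the count.} By Lemma~\ref{lem:wronskian}, the number of residue discs meeting~$Z$ is
\[
O\bigl(pm^{\nu+2}/A+m^{\nu+1}\bigr)=O\bigl(pm^{\nu+1-h}\bigr)=O\bigl(p^{1-\frac{h-\nu-1}{2h+1}}\bigr)\,.
\]
The exponent decreases as $h$ increases, and equals $\theta(c,\nu)$ at $h=c+\nu$.
\end{proof}
\end{proposition}

\section{Effective Chabauty--Kim}\label{s:effective}

We now drop the assumption that $p$ is large, and assemble the proofs of the main theorems.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $Z$ be the set to be counted. We first show that each residue disc contains $O(1)$ of its points. With $e=\dim\A=O(1)$, we have
\[
\dim W_k\cO(\A)\leq\binom{k+e}{e}\quad\text{and}\quad\dim W_k\cO(\Fil^0\backslash U)\geq\binom{\lfloor k/n\rfloor+e+1}{e+1}\,.
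\]
So for some $k=O(1)$ there is a non-zero $\alpha\in W_k\cO(\Fil^0\backslash U)$ with $\alpha\circ\lambda=0$. By \cite[Theorems~4.2.3 and~4.2.5]{Bet}, $\alpha\circ j$ is a non-zero Coleman algebraic function of weight at most~$k$, and it vanishes on~$Z$. It is shown in \cite[\S5.3, proof of Theorem~5.0.1]{Bet} that such a function has at most
\[
\kappa_p\cdot(4g+2r-2)^k\cdot\prod_{i=1}^{k-1}\bigl(1+\dim\mathrm{gr}^W_i\cO(\Fil^0\backslash U)\bigr)=O(1)
\]
zeroes among the $\Z_p$-points of each residue disc.

It remains to show that $Z$ meets $O(p^{\theta(c,\nu)})$ discs. This is trivial for $p=O(1)$, so we may use \S\ref{s:modp} and \S\ref{s:discs}. We may also discard the $O(1)$ discs meeting~$\cE$. Let $\mathrm s\colon\Fil^0\backslash U\to U$ be a filtered section, and define
\[
\Gamma\colon Y^\circ\times(\Fil^0U\times\A)\to U\,,\qquad\Gamma(y,f,a):=\Phi\bigl(y,\beta(y)^{-1}\cdot f\cdot\mathrm s(\lambda(a))\bigr)\,.
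\]
This is admissible, and $\Fil^0U\times\A$ has dimension $d-c$. For $z\in Z\cap\Y^\circ(\Z_p)$, Lemma~\ref{lem:beta} gives $J(z)\in\beta(z)^{-1}\cdot\Fil^0U\cdot\mathrm s(j(z))$. So $\Phi(z,J(z))$ lies in the closure of the image of $\Gamma(z,-)$, and Proposition~\ref{prop:discs} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the crystalline comparison isomorphism (see \cite[\S6]{Bet}), $\DdR(U)$ is a Frobenius-equivariant quotient of $U^\dR/W_{-n-1}$. The space $\Fil^0\backslash\DdR(U)$ has dimension $\sum_i\dim\HH^1_f(G_p,V_i)$ \cite[Corollary~3.1.11]{Bet}, and $\Fil^0\DdR(U)$ has $\dim\Fil^0\DdR(V_i)$ coordinates of weight~$i$. So Theorem~\ref{thm:local} applies, with the stated $c$ and~$\nu$, to each of the morphisms in Proposition~\ref{prop:cover}. Since $c\geq1$, we have $\#S<\dim U=O(1)$. The number of these morphisms is therefore $O(\prod_{\ell\notin S}n_\ell)$, and we sum over them.
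\end{proof}

\section{The full Chabauty--Kim locus}\label{s:full}

We finish by proving Theorem~\ref{thm:full}. Let $V_i=\mathrm{gr}^W_{-i}U^\et$ and $d_i=\dim V_i$, and let $d_i^\pm$ be the dimensions of the eigenspaces of complex conjugation on~$V_i$.

We first note that \eqref{eq:bk} holds when $g=0$ and $p$ is odd. In this case $V_i=0$ for odd~$i$, and over the splitting field~$L$ of~$D$, the representation $V_{2k}$ is a sum of copies of $\Q_p(k)$. The group $\HH^1_f(G_L,\Q_p(1-k))$ vanishes for $k=1$ by finiteness of the class group, and for $k\geq2$ by Soul\'e's theorem \cite{Sou} and Poitou--Tate duality.

So we may assume~\eqref{eq:bk}. The duality formula \cite[II.2.2.2]{FPR}, in the form recalled in \cite[\S2]{BCL}, then gives
\[
\dim\HH^1_f(G_\Q,V_i)=\dim\HH^1_f(G_p,V_i)-d_i^+-\dim\HH^0(G_\Q,V_i^*(1))
\]
for $i\geq2$, while $\dim\HH^1_f(G_\Q,V_1)=\rho$. We enlarge~$S$ to contain every prime with $n_\ell>1$. This enlarges the locus, keeps $p\notin S$, and makes $\#S=s$ and $\prod_{\ell\notin S}n_\ell=1$. For $U=U^\et_n$, the integers of Theorem~\ref{thm:main} now satisfy
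\begin{equation}\label{eq:cnu}
c\geq\sum_{i=2}^nd_i^+-(\rho+s)\quad\text{and}\quad\nu\leq\sum_{i\leq n/2}d_i+(\rho+s)\,.
\end{equation}

Let $r_1=\#D(\mathbb R)$. The dimension of $\mathrm{gr}^W\cO(U^\et)$ and the trace of complex conjugation on it are computed in \cite[\S2]{BCL}, and give the identities
\begin{align*}
\prod_i(1-t^i)^{-d_i}&=\frac1{1-2gt-(r-1)t^2}\,,\\
\prod_i(1-t^i)^{-d_i^+}(1+t^i)^{-d_i^-}&=\frac1{1+(r_1-1)t^2}\,.
\end{align*}
In particular, the $d_i^\pm$ depend only on $g$, $r$ and $r_1\leq r$. Let $t_0$ be the radius of convergence of the first series. Hyperbolicity gives $t_0<1$, and we have $\limsup d_i^{1/i}=t_0^{-1}$. Multiplying the two identities yields
\[
\prod_i(1-t^i)^{-2d_i^+}\cdot\prod_i(1-t^{2i})^{-d_i^-}=\frac1{(1+(r_1-1)t^2)(1-2gt-(r-1)t^2)}\,.
\]
The right-hand side has radius of convergence at most~$t_0$, whereas the second product on the left converges for $|t|<\sqrt{t_0}$. Hence $\limsup(d_i^+)^{1/i}=t_0^{-1}$ as well.

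Along a suitable sequence of depths~$n$, the lower bound for~$c$ in~\eqref{eq:cnu} is therefore $t_0^{-n+o(n)}$, while the upper bound for~$\nu$ is at most $t_0^{-n/2+o(n)}$. So there is an~$n$, bounded in terms of $g$, $r$, $\rho+s$ and~$\eps$, for which $c\geq1$ and $\theta(c,\nu)\leq\frac12+\eps$. Applying Theorem~\ref{thm:main} to $U^\et_n$ proves Theorem~\ref{thm:full}.\qed

\end{document}
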